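\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}
\newtheorem{df}{Definition}
\newtheorem{obs}{Observation}

\newcommand{\Hy}{{\bf H}^3}
\newcommand{\Sp}{{\bf S}^2}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Bb}{{\mathcal B}}
\newcommand{\wN}{\widetilde N}
\newcommand{\wL}{\widetilde{\mathcal L}}

\begin{document}
\title{Pseudo-Anosov flows and existence of tight laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Results}

An essential lamination is tight if the leaf space of its lift to the universal covering is Hausdorff.

\medskip
\noindent{\bf Tightening problem:} {\em If a closed 3-manifold contains an essential lamination, does it contain a tight one?}
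\medskip

Tightness is the hypothesis under which Kuessner \cite{ku} extends Agol's volume bound and, using the circle actions of Calegari and Dunfield \cite{cd}, excludes laminations from the Weeks manifold. To go beyond it, \cite{ku} quotes a preprint of Li \cite{li}, which answers the question for transversely orientable laminations.

A main source of laminations without transverse orientation are pseudo-Anosov flows, among which we count Anosov flows. Their stable laminations are often not tight. For example, they fail to be tight for every Anosov flow which is not $\R$-covered. We solve the tightening problem for all manifolds with such a flow.

\begin{thm}\label{T1}
Every closed, orientable 3-manifold with a pseudo-Anosov flow contains a tight essential lamination.
\end{thm}

For hyperbolic manifolds we prove more. This needs two definitions.

\medskip
\noindent{\bf Definition (Quasigeodesic lamination):} {\em An essential lamination of a closed hyperbolic 3-manifold is quasigeodesic if the lifts of its leaves are quasi-isometrically embedded in $\Hy$, with uniform constants.}

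\medskip
\noindent{\bf Definition (Crossing):} {\em Two Jordan curves in $\Sp$ cross if one of them meets both complementary components of the other.}
\medskip

Quasigeodesic laminations are tight. Calegari \cite{cal2} asked whether they exist as soon as essential laminations do.

\begin{thm}\label{T2}
Let $M$ be a closed, orientable, hyperbolic 3-manifold with a pseudo-Anosov flow which is not an $\R$-covered Anosov flow. Then $M$ contains a quasigeodesic lamination.
\end{thm}

This was known for suspension flows \cite{ct} and, more generally, for quasigeodesic flows whose stable leaf space is already Hausdorff \cite{fe99}. In those cases the stable lamination itself is quasigeodesic. In general one has to build a different lamination. We do so on the sphere at infinity, using the following criterion.

\begin{thm}\label{T3}
A closed, orientable, hyperbolic 3-manifold $\Hy/\Gamma$ contains a quasigeodesic lamination if and only if some quasicircle in $\Sp=\partial\Hy$ crosses none of its $\Gamma$-translates.
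\end{thm}

For the limit set of a closed surface group, the surface is provided by \cite{fhs}. Theorem \ref{T3} assumes nothing about the stabilizer of the curve.

\begin{cor}\label{C1}
If a closed, orientable, hyperbolic 3-manifold has a quasigeodesic flow, or an Anosov flow which is not $\R$-covered, then it contains a genuine quasigeodesic lamination.
\end{cor}

We do not settle the tightening problem in full. Granting \cite{li}, it remains open for those manifolds which have neither a pseudo-Anosov flow nor a transversely orientable essential lamination.

The idea of Theorem \ref{T2} is easiest to explain for a quasigeodesic flow. The ideal boundary of a stable leaf is a closed curve in $\Sp$, and non-separated leaves give it infinitely many loops. One would like to erase them. But two loops can overlap, and then erasing one destroys the other. They lie on opposite sides of the leaf, so a transverse orientation would tell us which to prefer. Without one, we add the loops modulo 2, with coefficients given by M\"obius inversion over their order by inclusion. Each loop is the ideal boundary of another stable leaf, and therefore the additions can be realized by sliding edges in a tree. This is why the resulting curves do not cross. Section \ref{S3} proves Theorem \ref{T3}, Sections \ref{S4} and \ref{S5} construct the curves, and Section \ref{S6} deals with flows which are not quasigeodesic.

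The paper depends throughout on Fenley's work on lozenges. Taking limits of long chains of lozenges, as in Section \ref{S6}, is an idea from \cite{fe22}. The use of crossing components in that section comes from \cite{ss}.

\section{Preliminaries}

Until Section \ref{S7}, $M=\Hy/\Gamma$ is closed, orientable and hyperbolic.

\subsection{Laminations and quasicircles}

For essential laminations we refer to \cite{go}. Foliations and incompressible surfaces are included. In the lift of a quasigeodesic lamination, let $p_n\to p$ and $q_n\to q$, with $p_n,q_n$ on a common leaf. Their leafwise distances are bounded, so $p,q$ lie on a common leaf. Thus there are no non-separated leaves, and the lamination is tight.

A $K$-quasicircle is the image of a round circle under a $K$-quasiconformal homeomorphism of $\Sp$. A Jordan curve in the plane is a quasicircle if and only if it has bounded turning: any two of its points bound an arc whose diameter is at most a constant times their distance \cite{ah}. The $K$-quasicircles of spherical diameter $\ge\delta$ form a compact set in the Hausdorff metric.

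A {\bf family} is a nonempty, closed, $\Gamma$-invariant subset of the space of $K$-quasicircles, for some $K$. Every orbit in this space meets a fixed compact set, so every family contains a minimal one.

Two quasicircles cross if and only if all four intersections of their complementary discs are nonempty. This is an open condition in a family. If $C'\ne C$ does not cross $C$, it lies in exactly one of the two closed discs bounded by $C$. We then speak of the side of $C$ on which $C'$ lies, and of $C$ separating two such curves.

\subsection{Pseudo-Anosov flows}

Let $\Oo$ be the orbit space of the lifted flow. It is a plane with singular stable and unstable foliations, and the lifted flow is conjugate to the vertical flow on $\Oo\times\R$ \cite{fm}. In particular, points of one orbit at bounded distance in $\Hy$ are at bounded distance along the orbit. We write $S(x)$ and $U(x)$ for the stable and unstable leaf of $x$, in $\Oo$ or in $\Hy$. In $\Oo$, a stable and an unstable leaf meet at most once, and a leaf contains at most one periodic point. Singular points are periodic.

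A {\bf lozenge} is an open region in $\Oo$, foliated as a product, and bounded by one stable and one unstable ray from each of two corners. These four open rays are its sides. The stable leaf of either corner is disjoint from the unstable leaf of the other. We use the following facts.

\begin{itemize}
\item[(P1)] Any two fixed points of an element $g\neq1$ are joined by a chain of lozenges, consecutive ones sharing a corner, whose corners are fixed by a power of $g$. The two corner orbits of each lozenge are translated in opposite directions with respect to the flow (\cite{fe99}, Theorem 4.8).
\item[(P2)] Non-separated stable leaves are periodic. Their periodic points are joined by a chain of an even number of lozenges, consecutive ones sharing an unstable side. Conversely, two lozenges sharing an unstable side have non-separated stable leaves at their outer corners. There are finitely many such leaves modulo $\Gamma$, and an infinite chain of this kind would give $\Z^2\subset\Gamma$. The same holds with stable and unstable exchanged (\cite{fe99}, Theorem 4.9).
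\item[(P3)] The flow is quasigeodesic if and only if the number of closed orbits in a free homotopy class is bounded. In any case, the Hausdorff distance between the corner orbits of a periodic lozenge is bounded by a constant depending only on the flow \cite{fe16}.
\item[(P4)] An Anosov flow on $M$ which is not $\R$-covered is quasigeodesic \cite{fe22}.
\end{itemize}

\section{Spanning quasicircles by laminations}\label{S3}

\subsection{Disconnected families}

\begin{lem}\label{split}
Let a family $\Cc$ be partitioned, $\Gamma$-invariantly, into at least two open classes. Assume that for each class $A$ and each $C\in\Cc-A$, all curves of $A$ lie in one closed disc bounded by $C$. Then $M$ contains a closed, embedded, quasi-Fuchsian surface.
\end{lem}

\begin{proof}
Say that a class $B$ is between two other classes $A,A'$ if some curve of $B$ separates them. If so, $A$ is not between $B$ and $A'$, since otherwise $A'$ would lie in two closed discs with disjoint interiors and distinct boundaries. Moreover, for any further class $A''$, $B$ is between $A,A''$ or between $A'',A'$. Thus the classes form a pretree. The curves separating $A$ from $A'$ have diameters bounded below, so by compactness they belong to finitely many classes. Therefore the pretree embeds equivariantly in a simplicial tree, in which every edge has a class as one of its vertices \cite{bow,ss}.

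Fix a class $A$ and $C\in A$. There is another class, so the union of the curves in $A$ misses an open disc. Hence the limit set of the stabilizer of $A$ is not $\Sp$, and every open set contains arbitrarily small translates of $A$. The small disc bounded by a curve of such a translate misses $A$. Choose such discs on both sides of $C$, and $g\in\Gamma$ with one fixed point in each. For large $n$, $A$ is between $g^{-n}A$ and $g^nA$, so $\Gamma$ has no fixed point in the tree.

It follows that $M$ contains an incompressible surface whose group fixes an edge \cite{cs}. Its limit set is not $\Sp$, so it is quasi-Fuchsian by the theorem of Thurston and Bonahon \cite{bon}.
\end{proof}

\subsection{Construction of $N$}

Let $\Cc$ be a minimal family of pairwise non-crossing curves without isolated points. We build a 3-manifold around an abstract lamination whose leaves correspond to the curves of $\Cc$.

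The curves near a given one separate two fixed points. They are therefore linearly ordered, and a curve separating two of them is again near the given one. So $\Cc$ is locally a compact subset of $\R$, compatibly with separation. By minimality it is either locally an interval or locally a Cantor set.

\medskip
\noindent{\bf The leaves.} The welding homeomorphism between the two sides of $C\in\Cc$ has a unique quasiconformal minimal Lagrangian extension \cite{bs}, whose dilatation is bounded in terms of $K$ \cite{se}. The inverse of such a map is again minimal Lagrangian. We obtain an involution $\rho_C$ of $\Sp$ which fixes $C$ and exchanges its sides. It preserves Poincar\'e area, so it is uniformly bilipschitz for the Poincar\'e metrics. By uniqueness it is natural under M\"obius maps. By uniqueness and elliptic regularity it depends continuously on $C$, together with its derivatives away from $C$.

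Let $P(C)=(\Sp-C)/\rho_C$, with the sum of the two Poincar\'e metrics. The union $\wL$ of these planes is a lamination with transversals in $\Cc$. Project the two points $w,\rho_C(w)$ to the convex hull of $C$ and take the midpoint. This defines a proper equivariant map $\pi:\wL\to\Hy$. Since the curves are $K$-quasicircles, $\pi$ embeds the planes $P(C)$ uniformly quasi-isometrically. In particular $\Gamma$ acts freely, properly and cocompactly on $\wL$.

If $\Cc$ is locally an interval, put $\wN=\wL$. Otherwise we thicken $\wL$ as follows.

\medskip
\noindent{\bf The gaps.} A curve is isolated in $\Cc$ on at most one side. If $C$ has an isolated side, let $D(C)$ be the open disc on its {\em other} side, and identify $P(C)$ with $D(C)$. On these curves, the relation of not being separated by a curve of $\Cc$ is an equivalence relation. Its classes are called {\bf gaps}. The discs $D(C)$ for $C$ in one gap are pairwise disjoint.

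Triangulate the leaves, $\Gamma$-invariantly and in a transversally locally constant way \cite{alm}. Then $\wL$ is a union of finitely many orbits of prisms $\Delta\times T$, where $\Delta$ is a triangle and $T\subset\Cc$ is an open and compact order interval. Keeping the triangulation fixed, we subdivide the sets $T$ finely. Below, ``small'' means tending to zero with the mesh of this subdivision.

If $C,C'$ are consecutive in $T$, we match the triangles $\Delta\times\{C\}$ and $\Delta\times\{C'\}$. Let $Y(C,C')\subset P(C)$ be the union of the triangles matched with triangles of $P(C')$. Matched points are much closer than distinct vertices of a leaf. So the matchings combine to a simplicial isomorphism $Y(C,C')\to Y(C',C)$.

\begin{obs}\label{view}
Let $x\in Y(C,C')$ be matched with $x'$, and let $C''$ be a third curve of the same gap. In the visual metric from $\pi(x)$, the points $x,x'$ are at definite distance from $C$, while
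$$D(C'')\cup Y(C,C'')\cup Y(C',C'')$$
is a set of small diameter close to $C$.
\end{obs}

\begin{proof}
The first claim follows from cocompactness. The complement of $D(C)\cup D(C')$ lies in a small neighborhood of $C$. So the quasidisc $D(C'')$ contains no round disc of definite size, and hence it is small. If $y\in Y(C,C'')$, then $D(C'')$ contains a disc of definite visual size from $\pi(y)$. So $\pi(y)$ is at bounded distance from the convex hull of $D(C'')$, which forces $y$ to be close to $D(C'')$. The same holds for $C'$.
\end{proof}

In particular, the sets $Y(C,\cdot)$ in one plane are disjoint. For each unordered pair $\{C,C'\}$ glue in $Y(C,C')\times[0,1]$ between the two planes, so that in each prism $T$ is completed to an interval.

Near a point of $\wL$, all but finitely many complementary intervals of the transversal are filled over a whole disc. Hence the sets $Y$ have only finitely many orbits of boundary edges and vertices. Remove small neighborhoods of the vertices where $Y$ is not a surface, and then discard the compact components of $Y$, together with the products over them. The result $\wN$ is a 3-manifold with boundary, and $N=\wN/\Gamma$ is compact.

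$N$ is orientable. Indeed, a transverse direction selects a side of $C$ and thus an orientation of $P(C)$, and reversing the direction reverses this orientation.

\subsection{The boundary of $N$}

For a gap $V$, let $N_V$ be the union of its planes and of the products between them. Each component of $\partial\wN$ lies in some $N_V$. It consists of unmatched parts of planes and of components of $\partial Y\times[0,1]$.

A closed curve of $\partial Y$ bounds an unmatched disc in both planes, because no component of any $Y$ is compact. So it gives a sphere in $\partial\wN$. The other components of $\partial Y$ are lines $\ell$, and we call $\ell\times[0,1]$ a {\bf strip}.

\begin{lem}\label{planar}
If the subdivision is fine enough, then\\
a) every strip separates its component of $N_V$,\\
b) every component of $\partial\wN$ is planar.
\end{lem}

\begin{proof}
a) Let $\ell\subset D(C)$ and $\ell'\subset D(C')$ be the boundary lines of the strip. By compactness of $\partial N$ they are invariant under some $g\ne1$. Together with the fixed points of $g$ they form a Jordan curve $\Theta\subset\Sp$.

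We claim that the barycenters $x,x'$ of any two matched triangles in $N_V$ lie on the same side of $\Theta$. If the triangles belong to a pair other than $\{C,C'\}$, then by Observation \ref{view} the curve $\Theta$, seen from $\pi(x)$, is small and far from $x$ and $x'$. Now let $x\in D(C)$ and $x'\in D(C')$. In the Poincar\'e metric of the side opposite to $D(C)$, $\ell'$ is uniformly close to $\rho_C(\ell)$ and $x'$ is close to $\rho_C(x)$. Also $x$ is at definite distance from $\ell$. So we may replace $\ell',x'$ by $\rho_C(\ell),\rho_C(x)$, and then the claim holds by symmetry.

The two halves of $D(C)-\ell$ lie on opposite sides of $\Theta$, and so do those of $D(C')-\ell'$. Every other disc of the gap lies on one side. By the claim, the side extends to a locally constant function on the complement of the strip in $N_V$. This proves a).

b) Let $\Sigma$ be a component of $\partial\wN$ which is not a sphere. Its horizontal part is a subset of the disjoint discs $D(C)$. For each strip of $\Sigma$, let $O$ be the open disc bounded by $\Theta$ on the side of $Y$. Since $\Sigma$ is connected, the proof of a) shows that $O$ misses the horizontal part of $\Sigma$. In particular it misses the curves $\Theta$ of the other strips of $\Sigma$, so the discs $O$ are pairwise disjoint. Mapping each strip onto $O\cup\ell\cup\ell'$ embeds $\Sigma$ in $\Sp$.
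\end{proof}

\begin{lem}\label{simply}
Let $X$ be obtained from $\wN$ by coning off each boundary component. Then the components of $X$ are simply connected.
\end{lem}

\begin{proof}
By a fiber we mean a plane $P(C)$ which belongs to no gap, or a component of some $N_V$ together with its cones. A component of $Y\times[0,1]$, with its holes filled by the cones on spheres, is simply connected. These pieces and the other cones are glued along strips. By Lemma \ref{planar}a), all fibers are simply connected.

Every loop in $X$ is homotopic to a finite concatenation of paths in fibers and transverse segments. Each transverse segment runs through an interval of $\Cc$. Two such intervals intersect in an interval. After subdividing, and absorbing into the fibers those parts which only cross a gap, we may assume that any two of the intervals coincide or have disjoint interiors.

If consecutive segments never ran through the same interval in opposite directions, the curves crossed by the loop would be strictly nested, and the loop could not close up. So, unless there are no segments, there is such a consecutive pair. For each $C$ in their interval, join the two segments by a path in $P(C)$. The homotopy class of the resulting shortcut is locally constant in $C$. It does not change across a gap, because fibers are simply connected. For the same reason, at the far end of the interval it is the class of the original path. So both segments can be removed. By induction the loop is homotopic into a fiber.
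\end{proof}

\subsection{Proof of Theorem \ref{T3}}

The lifted leaves of a quasigeodesic lamination are quasi-isometric to ${\bf H}^2$ \cite{can}. So their limit sets are quasicircles, which do not cross because the leaves are disjoint.

Conversely, let a quasicircle cross none of its translates. Its orbit closure contains a minimal family $\Cc$ of pairwise non-crossing curves. A closed quasi-Fuchsian surface is a quasigeodesic lamination, so we are done whenever Lemma \ref{split} applies. If $\Cc$ has an isolated point, then it is discrete, and Lemma \ref{split} applies with one curve in each class.

Otherwise construct $\wN$. Its components partition $\Cc$ into open classes. If $C$ is not in the class $A$, then the side of $C$ on which a curve of $A$ lies is locally constant, and it is the same for curves of one gap. Hence it is constant on $A$. So Lemma \ref{split} applies unless $\wN$ is connected, which we now assume.

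Each component $\Sigma$ of $\partial\wN$ is a planar regular covering of a closed orientable surface $F\subset\partial N$. By Maskit's planarity theorem \cite{mas}, $\pi_1\Sigma$ is normally generated in $\pi_1F$ by powers of finitely many disjoint simple closed curves. As $\Gamma$ is torsion-free, these curves themselves lift to $\Sigma$. Attach 2-handles to $N$ along them, for all $F$, and cap off all boundary spheres. By Lemma \ref{simply}, the resulting manifold $N^+$ has fundamental group $\Gamma$.

By the prime decomposition and the Poincar\'e conjecture, $N^+$ is irreducible, and hence aspherical. It is closed because $H_3(\Gamma)\ne0$. So the identification of fundamental groups is induced by a homeomorphism $N^+\to M$ \cite{gmt}. This embeds $\wL/\Gamma$ in $M$ as a lamination, whose leaves we may assume to be smooth \cite{cal1}.

The lifted embedding $\wL\to\Hy$ is equivariant, hence at bounded distance from $\pi$. So the lifted leaves are uniformly quasi-isometrically embedded planes. It follows that there are no sphere or torus leaves, and that the complementary regions are irreducible with incompressible boundary. An end-compression would give arbitrarily short transversals meeting a lifted leaf twice, whereas short transversals inject into $\Cc$. Thus the lamination is essential. \qed

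\section{Loops in the boundary of a stable leaf}\label{S4}

In Sections \ref{S4} and \ref{S5} we fix a {\bf quasigeodesic} pseudo-Anosov flow on $M$. Its orbits are at uniformly bounded distance from geodesics. The endpoint maps $e^\pm:\Oo\to\Sp$ are continuous and nowhere equal, $e^+$ is constant on stable leaves, and $e^-$ is constant on unstable leaves \cite{fm,fe16}.

The letter $\lambda$ will denote a nonsingular stable leaf in $\Oo$. Given $\lambda$, we use an upper half-space model with $e^+(\lambda)=\infty$, and put
$$c=e^-|_\lambda:\lambda\to{\bf C},\qquad |I|={\rm diam}\,c(I)\quad\mbox{for intervals }I\subset\lambda .$$
Ratios of these numbers do not depend on the model. The map $c$ is proper. It is constant on no interval, for otherwise a part of the leaf with exponential area growth would stay near a geodesic, although it meets each flow box only once.

The plane in $\Hy$ over $\lambda$ is boundedly homotopic to the vertical ruled surface over $c$. Counting intersections modulo 2 gives:

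\begin{obs}\label{wind}
The limit set of this plane is the closed curve $c(\lambda)\cup\{e^+(\lambda)\}$. Two points off the curve lie on the same side of the plane if and only if the curve has the same winding number modulo 2 around them. This also holds for the plane over the boundary of a complementary component of a singular stable leaf.
\end{obs}

\subsection{Rows}

A {\bf row} $R$ is a maximal sequence of lozenges $L_1,\ldots,L_k$, $k\ge2$, in which consecutive ones share an unstable side. Let $u_0,\ldots,u_k$ be the unstable sides and $x_0,\ldots,x_k$ their corners. By (P2) there are finitely many rows modulo $\Gamma$, and the corners of a row are fixed by some $g\ne1$. By (P1), the points $e^-(x_i)$ alternate between the two fixed points of $g$. If $\lambda$ meets one $u_i$, it meets all of them. We then say that $\lambda$ crosses $R$, and write $R_\lambda$ for the segment from $u_0$ to $u_k$.

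\begin{lem}\label{return}
There is $A\ge1$ with the following property. If $x,y\in\lambda$ and $|c(x)-c(y)|\le\epsilon$, then either $|[x,y]|\le A\epsilon$, or $\lambda$ crosses a row in points $p\in u_i$, $q\in u_j$ such that $i-j$ is even and nonzero and
$$|[x,p]|\le A\epsilon,\qquad |[y,q]|\le A\epsilon .$$
\end{lem}

\begin{proof}
Suppose that $\lambda_n,x_n',y_n',\epsilon_n$ violate the statement for $A=n$. Normalize the models so that $\epsilon_n=1$ and $c(x'_n)=0$. Both orbits pass within bounded distance of the point at height 1 over 0. After applying elements of $\Gamma$ and passing to a subsequence, the models converge, $x'_n\to x$ and $y'_n\to y$. On a compact subset of $\Oo$, $e^-$ stays away from $e^+$. So segments of $\lambda_n$ which remain in a compact set have bounded size.

If $S(x)=S(y)$, then the segments $[x'_n,y'_n]$ converge to $[x,y]$, which is a contradiction. (If this leaf is singular, we may assume that all $\lambda_n$ lie in one complementary component, and $x,y$ lie on its boundary.)

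Otherwise $S(x)$ and $S(y)$ are non-separated. By (P2) they contain corners $x_i,x_j$ of a row, with $i-j$ even. The leaves $\lambda_n$ approach each of them from the component containing the other. So for large $n$ they cross the row, in points $p_n\to x_i$ and $q_n\to x_j$. By the first case, $[x'_n,p_n]$ and $[y'_n,q_n]$ have bounded size. This is again a contradiction.
\end{proof}

\subsection{Bridges}

We pair off the lozenges of each row as $(L_1,L_2),(L_3,L_4),\ldots$, leaving out $L_k$ if $k$ is odd. This can be done $\Gamma$-invariantly. Indeed, an element $h$ reversing a row of odd length would exchange the corners of the middle lozenge. Then $h^2$ would translate both corner orbits in the same direction, contradicting (P1).

\begin{df}
Each chosen pair $J=(L_{2i-1},L_{2i})$ is a {\bf bridge}. Its {\bf middle side} is $u_J=u_{2i-1}$. Its {\bf base} $\beta_J$ is the line formed by $x_{2i-1}$ and the two stable sides at this corner. We write $J'\prec J$ if $u_{J'}$ meets one of the two lozenges of $J$.

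If $\lambda$ crosses the row $R$ of $J$, then $J_\lambda$ is the segment of $\lambda$ from $u_{2i-2}$ to $u_{2i}$, the {\bf pivot} is $b_J=\lambda\cap u_J$, and $\|J\|=|R_\lambda|$.
\end{df}

The two ends of $J_\lambda$ have the same image $e^+(\beta_J)$. The unstable leaves between them are those which meet $\beta_J$. So $c|_{J_\lambda}$ is a loop, and it is the ideal boundary of the plane over $\beta_J$.

\begin{lem}\label{order}
Let $\lambda$ cross $J$, and let $J'\ne J$. The following are equivalent:\\
i) $J'\prec J$,\\
ii) $u_{J'}$ meets $\beta_J$,\\
iii) $\lambda$ crosses $J'$ and $b_{J'}\in J_\lambda$,\\
iv) $\lambda$ crosses $J'$ and $J'_\lambda$ lies in one of the two open lozenges of $J$.\\
In particular $\prec$ is a strict partial order.
\end{lem}

\begin{proof}
Let $u_{J'}$ meet the lozenge $L$ of $J$. This ray leaves $L$ through a stable side $\sigma_1$. Follow $\sigma_1$ from there, away from its corner. It crosses a lozenge of $J'$ and meets an outer side $v$ of $J'$. So the leaf of $v$ passes through $L$.

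The corner $x'$ of $u_{J'}$ is not in $L$, because $S(x')$ would then meet the leaf of $v$. It is not on a side of $L$, since these contain no periodic points. Hence $u_{J'}$ also meets the other stable side $\sigma_2$. The same argument with $\sigma_2$, which runs in the opposite direction, shows that the leaf of the other outer side passes through $L$. This proves ii) and iv).

Clearly iv) implies iii). Also ii) implies i), because $u_{J'}$ contains no periodic point. Finally, iii) implies i) unless $u_{J'}$ is an unstable side of $J$. In that case $J'$ lies in the same row and equals $J$.
\end{proof}

Two incomparable bridges may still overlap in $\lambda$. The next lemma keeps such overlaps away from the pivots.

\begin{lem}\label{pivot}
There is $\eta\in(0,1)$ such that for every $\lambda$ crossing a row $R$ with a bridge $J$:\\
a) $|\lambda\cap L|\ge\eta|R_\lambda|$ for every lozenge $L$ of $R$,\\
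b) the interval $I(J)=\{x\in\lambda:|[x,b_J]|<\eta\|J\|\}\subset J_\lambda$ is disjoint from $J'_\lambda$ for every bridge $J'\neq J$ which is crossed by $\lambda$ and incomparable with $J$.
\end{lem}

\begin{proof}
There are finitely many rows modulo $\Gamma$, and the stabilizer of a row acts cocompactly on the stable leaves crossing it. So we may fix $R$ and $J$ and let $\lambda$ vary in a compact set of leaves. Then a) follows by continuity. For b) it suffices to find a neighborhood of the leaf of $u_J$, among the unstable leaves crossing $J$, which all these $J'_\lambda$ miss.

Suppose $J'_\lambda$ meets the lozenge $L$ of $J$. By Lemma \ref{order} neither bridge contains the pivot of the other. So $J'_\lambda$ has an end in $L$, on an outer side $v'$ of $J'$, and from there runs away from $b_J$. The lozenge $L'$ of $J'$ at $v'$ meets the outer side $v$ of $L$.

The ray $v'$ does not meet $\beta_J$. Otherwise $\beta_J$ would cross $L'$ and so meet the leaf of $v$, from which it is disjoint. Hence the corner of $v'$ lies in $L$, between $\lambda$ and $\beta_J$. If $v'$ is near $u_J$, this corner lies in a fixed compact rectangle. The corners of rows form a closed discrete subset of $\Oo$. So only finitely many leaves $v'$ occur near $u_J$, which gives the required neighborhood.
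\end{proof}

\begin{obs}\label{finite}
a) A compact interval of $\lambda$ contains the pivots of only finitely many bridges with $\|J\|\ge\delta>0$.\\
b) The image under $c$ of a compact interval is nowhere dense.
\end{obs}

\begin{proof}
a) Of two distinct bridges, one does not contain the pivot of the other. So the interval between their pivots has size at least $\eta\delta$.

b) Letting $\epsilon\to0$ in Lemma \ref{return} and using a), we see that $c$ identifies only points on sides of rows. So it has countably many multiple points. If the image contained a disc, cut the interval into finitely many pieces whose images are smaller than this disc. The images would disconnect the complement of a countable set in the disc, which is impossible.
\end{proof}

\section{A sliding procedure}\label{S5}

\subsection{Definition of the cycles}

We regard finite unions of compact intervals in $\lambda$ as chains modulo 2. Let $\Bb$ be a finite set of bridges. For $J\in\Bb$, and $\lambda$ crossing $J$, define recursively
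\begin{equation}\label{defZ}
Z(J)=Z_\Bb(J)=J_\lambda+\sum_{J'\in\Bb,\ J'\prec J}Z(J').
\end{equation}
As a set of unstable leaves, $Z(J)$ does not depend on $\lambda$. Hence neither does its image under $c$.

\medskip
\noindent{\bf Example.} Let $\Bb=\{J,J_1,J_2\}$, where $J_1,J_2\prec J$ overlap, say $(J_i)_\lambda=[p_i,q_i]$ with
$$p_1<b_{J_1}<p_2<q_1<b_{J_2}<q_2 .$$
Then $Z(J)$ follows $\lambda$ to $p_1$ and jumps to $q_1$. It runs {\em backwards} to $p_2$, jumps to $q_2$, and continues forwards. Both double points have disappeared, and neither loop has been preferred.
\medskip

Let $G$ be the graph obtained from $J_\lambda$ by identifying the two ends of $J'_\lambda$ for every $J'\in\Bb$ with $J'\preceq J$. The map $c$ descends to $G$.

\begin{lem}\label{cycle}
a) Every cycle $w$ in $G$ is the sum of the $Z(J')$ over those $J'\in\Bb$, $J'\preceq J$, whose pivots lie in $w$.\\
b) $Z(J)$ is an embedded circle in $G$. It contains $b_J$ and the ends of $J_\lambda$.\\
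c) $Z(J)$ is disjoint from $I(J')$ for all $J'\in\Bb$ with $J'\prec J$.
\end{lem}

\begin{proof}
By induction, (\ref{defZ}) and Lemma \ref{order} show that $Z(J')\subset J'_\lambda$ contains the pivot of $J'$ and no other pivot from $\Bb$. The loops $J'_\lambda$ span the cycles of $G$, hence so do the $Z(J')$. This proves a).

In particular $Z(J)$ contains no other nonzero cycle, so it is an embedded circle. It contains the ends of $J_\lambda$ because the smaller bridges lie in the interior.

For c), let $y\in I(J')$ not be an end of a bridge. Let $f(J'')$ be the coefficient of $y$ in $Z(J'')$. It vanishes unless $y\in J''_\lambda$. By Lemma \ref{pivot}, every such $J''$ is comparable with $J'$. Formula (\ref{defZ}) says that $\sum_{J''\preceq J_0}f(J'')=1$ whenever $y\in(J_0)_\lambda$. Subtracting this equation for $J'$ from the one for $J_0\succ J'$ gives
$$\sum_{J'\prec J''\preceq J_0}f(J'')=0 .$$
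By induction, $f(J_0)=0$ for all $J_0\succ J'$.
\end{proof}

\subsection{Bounded turning}

Fix $J$ and $\lambda$. Let $\delta(\Bb)$ be the supremum of $\|J'\|$ over the bridges $J'\prec J$ not in $\Bb$. By Observation \ref{finite}, it tends to 0 as $\Bb$ exhausts the set of all bridges.

\begin{lem}\label{turn}
There is a constant $A'$ such that for $\epsilon>\delta(\Bb)$, any $x,y\in Z(J)$ with $|c(x)-c(y)|\le\epsilon$ bound an arc of $Z(J)$ whose image has diameter at most $A'\epsilon$.
\end{lem}

\begin{proof}
Let $A_1=2A+A/\eta$. We first find a chain $w$ in $G$ with boundary $x+y$, made of at most two intervals of size at most $A_1\epsilon$, each having $x$ or $y$ as an end.

Apply Lemma \ref{return}. In the first alternative, or if the row satisfies $|R_\lambda|\le A\epsilon/\eta$, take $w=[x,y]$. So assume $\eta|R_\lambda|>A\epsilon$. By Lemma \ref{pivot}a), neither $[x,p]$ nor $[y,q]$ crosses a whole lozenge of $R$. As $[p,q]$ crosses at least two, $J_\lambda$ does not lie in a single lozenge of $R$.

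So each bridge $J'\ne J$ of $R$ is either incomparable with $J$, or satisfies $J'\prec J$. In the latter case it belongs to $\Bb$, since $\|J'\|>\epsilon$. By Lemma \ref{pivot}b) or Lemma \ref{cycle}c), $x,y\notin I(J')$. Hence
\begin{equation}\label{avoid}
b_{J'}\notin[x,p]\cup[y,q]\qquad\mbox{for all bridges $J'\ne J$ of $R$.}
\end{equation}
Suppose $i,j$ are odd. Then one of $p,q$ is a pivot, and by (\ref{avoid}) it is $b_J$. The other one is then separated from $J_\lambda$ by a whole lozenge, which is impossible.

So $i,j$ are even and $[p,q]$ is a union of bridges. By (\ref{avoid}), each of them is $J$ or has its pivot in $[x,y]\subset J_\lambda$. Thus they are $\preceq J$ and belong to $\Bb$. So $p$ and $q$ are identified in $G$, and we take $w=[x,p]+[q,y]$.

Now let $w'$ be the sum of $w$ and the cycles $Z(J')$, over all $J'\in\Bb$ with $J'\prec J$ and $b_{J'}\in w$. By Lemma \ref{cycle}c), these bridges have $\|J'\|\le A_1\epsilon/\eta$. So the image of $w'$ has diameter at most $A'\epsilon$, where $A'=2A_1(1+1/\eta)$. The chain $w'$ has boundary $x+y$ and contains no pivot from $\Bb$, except possibly $b_J$. By Lemma \ref{cycle}a), its sum with an arc of $Z(J)$ from $x$ to $y$ is $0$ or $Z(J)$. Hence $w'$ is one of the two arcs.
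\end{proof}

\begin{lem}\label{limit}
As $\Bb$ exhausts the set of all bridges, the sets $c(Z_\Bb(J))$ converge to a quasicircle $C(J)$, and $C(gJ)=gC(J)$ for all $g\in\Gamma$. Along a subsequence of any exhaustion, suitable parametrizations of the loops converge uniformly to a homeomorphism onto $C(J)$.
\end{lem}

\begin{proof}
Let $\Bb\subset\Bb'$. By Lemma \ref{cycle}a), $Z_{\Bb'}(J)$ is the sum of $Z_\Bb(J)$ and of cycles $Z_{\Bb'}(J')$ with $J'\notin\Bb$ and $b_{J'}\in Z_\Bb(J)$. So its image lies within $\delta(\Bb)$ of $c(Z_\Bb(J))$. Hence any two subsequential Hausdorff limits contain each other. This gives a well-defined continuum $C(J)$, which depends equivariantly on $J$. By Lemma \ref{cycle}b) it is not a point.

For three distinct points of $C(J)$, choose approximating points on the circles $Z_\Bb(J)$, which we orient. By Lemma \ref{turn}, two choices for the same point are joined by an arc with small image. So for large $\Bb$ their cyclic order depends neither on the choices nor on a small perturbation of the three points. Along a diagonal subsequence we get a cyclic order on $C(J)$ with open intervals. No two points are adjacent, because the approximating arcs between them have nondegenerate connected limits. Hence $C(J)$ is a circle.

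It has bounded turning by Lemma \ref{turn}. If we cut it into finitely many small arcs, then by the same lemma the corresponding arcs of $Z_\Bb(J)$ have small images. This gives the last claim.
\end{proof}

\subsection{Sliding edges in a tree}

Call two functions with values in $\Z/2$ {\bf nested} if together they omit at least one of the four pairs of values. Let $E(J):\Oo\to\Z/2$ be the indicator function of the closed half-plane which is bounded by $\beta_J$ and does not contain the lozenges of $J$. For $J\in\Bb$, define recursively
$$F(J)=E(J)+\sum_{J'\in\Bb,\ J'\prec J}F(J').$$

\begin{lem}\label{slide}
The functions $F(J)$, $J\in\Bb$, are pairwise nested.
\end{lem}

\begin{proof}
The zero set of $E(J)$ is a complementary component of a stable leaf, and it determines $J$. So the functions $E(J)$ define distinct, pairwise nested partitions of $\Oo$. Hence there is a finite tree with edge set $\Bb$, and a map from $\Oo$ to its vertices, such that $E(J)$ is the indicator function of one side of the edge $J$.

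Travel along $u_J$, starting at its corner. The value of $E(J)$ changes at once. Afterwards, by Lemma \ref{order}, exactly the functions $E(J'')$ with $J\prec J''$ change, each of them once. So $J$, followed by these edges $J''$, forms a path $\pi_J$ in the tree, which starts on the side $E(J)=1$.

List $\Bb$ so that smaller bridges come first, and treat the edges in this order. To treat $J$, detach it from the second vertex of $\pi_J$ and attach it to the last vertex of $\pi_J$, together with the subtree behind it. The result is again a tree. The move adds the current indicator function of $J$ to that of each later edge of $\pi_J$, and changes no other one. The paths of the edges still to be treated do not contain $J$, so they are unaffected.

When $J$ is treated, its indicator function has thus become $F(J)$, and it does not change afterwards. So the functions $F(J)$ belong to the edges of the final tree.
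\end{proof}

\begin{pro}\label{P1}
If $M$ has a quasigeodesic pseudo-Anosov flow, then some quasicircle crosses none of its $\Gamma$-translates.
\end{pro}

\begin{proof}
If there are no rows, then $c(\lambda)\cup\{\infty\}$ is a quasicircle by Lemma \ref{return}. It crosses none of its translates, by Observation \ref{wind} and because leaves are disjoint.

Otherwise, we show that no two curves $C(J_1),C(J_2)$ cross. By Observation \ref{wind}, $E(J)$ extends to the points of $\Sp$ off the loop $c(J_\lambda)$. There it is the winding number of this loop modulo 2, up to an additive constant. So $F(J)$ is, up to a constant, the winding number of $c(Z_\Bb(J))$ modulo 2. This holds off a finite union of loops, which is nowhere dense by Observation \ref{finite}.

If $C(J_1)$ and $C(J_2)$ crossed, choose a closed disc in each of the four intersections of their complementary components. By Lemma \ref{limit}, for a suitable $\Bb$ the two winding numbers would take all four pairs of values on these discs. This contradicts Lemma \ref{slide}.
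\end{proof}

\section{Flows which are not quasigeodesic}\label{S6}

In view of (P4), only singular flows remain. We do not need to decide whether the hypothesis of the following proposition can hold.

\begin{pro}\label{P2}
If $M$ has a pseudo-Anosov flow which has a singular orbit and is not quasigeodesic, then $M$ contains a quasigeodesic lamination.
\end{pro}

Fix such a flow. Stable leaves will now be taken in $\Hy$. Call a geodesic or a ray {\bf $K$-steep} if
\begin{equation}\label{steep}
d(p,S)+d(q,S)\ge d(p,q)/K-K
\end{equation}
for all points $p,q$ on it and all stable leaves $S$.

\begin{lem}\label{wall}
For some $K$ there are a $K$-quasicircle $C$ and a point $z\in C$ such that all geodesics from $z$ to $C-\{z\}$ are $K$-steep.
\end{lem}

\begin{proof}
We let $K$ increase during the proof.

{\em Step 1: a bi-infinite sequence of orbits.} Call a point of $\Oo$ special if it is singular, or is the common corner of two lozenges sharing a side. There are finitely many special points modulo $\Gamma$, and each has a stabilizer of finite index in a maximal cyclic subgroup. So the number of special points fixed by one element $g\ne1$ is bounded.

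By (P3) and (P1) there are arbitrarily long periodic chains of lozenges with distinct corners. Hence there are arbitrarily long ones without special corners. In such a chain, with corners $x_i$, the two lozenges at $x_i$ lie in opposite quadrants. So both $S(x_i)$ and $U(x_i)$ separate $S(x_{i-1})$ from $S(x_{i+1})$. Thus an unstable leaf meets at most two of the leaves $S(x_i)$, and a flow box meets boundedly many of them.

A path from the orbit $x_i$ to the orbit $x_j$ meets all the intermediate leaves. A part of it lying in a stable leaf $S$ meets at most one of them. So, with (P3),
\begin{equation}\label{ladder}
d_{\rm Haus}(x_i,x_{i+1})\le K,\qquad d(x_i,S)+d(x_j,S)\ge|i-j|/K-K
\end{equation}
for all $i,j,S$, where $K$ depends only on the flow. Translate the middle orbits of longer and longer chains so that they meet a compact set. In the limit we get orbits $x_i$, $i\in\Z$, which satisfy (\ref{ladder}). In particular $d(x_i,x_j)\ge|i-j|/K-K$.

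{\em Step 2: an arc.} Orbits are uniformly properly embedded. So there are homeomorphisms $x_i\to x_{i+1}$ which move points a bounded distance. They give parametrizations $\Phi_i:\R\to x_i$ such that each sequence $(\Phi_i(t))_i$ is a uniform quasigeodesic satisfying an inequality (\ref{steep}). Its endpoints $f^\pm(t)$ are continuous in $t$.

If both $f^+$ and $f^-$ were constant, $x_0$ would stay near one of these sequences, and by (\ref{ladder}) it would be bounded. So we may assume that $f^+$ is not constant on a compact interval $I$. Fix $o\in\Phi_0(I)$. The rays from $o$ to $f^+(I)$ are $K$-steep.

Let $s,t\in I$, with $f^+(s),f^+(t)$ at visual distance at most $\epsilon<1$. Let $p$ be the point at distance $\log(1/\epsilon)$ from $o$ in the direction of $f^+(s)$. Some points $\Phi_j(s)$ and $\Phi_{j'}(t)$ are at bounded distance from $p$. By (\ref{ladder}), $|j-j'|$ is bounded. So the whole orbit segment $\Phi_j([s,t])$ is at bounded distance from $p$, and $f^+([s,t])$ has diameter $O(\epsilon)$. Thus $f^+(I)$ is an arc of bounded turning, and so part of a quasicircle.

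{\em Step 3: a circle.} Take points tending to infinity on the ray from $o$ to an interior point of this arc. Move them into a compact set by $g_n\in\Gamma$. Along a subsequence, $g_no\to z$ and the arcs $g_nf^+(I)$ converge to a quasicircle through $z$. The geodesics from $z$ to its other points are limits of $K$-steep rays.
\end{proof}

Let $w\in\Sp$ be the endpoint of a $K$-steep ray. For each stable leaf $S$, the distance to $S$ tends to infinity along this ray. So all rays to $w$ end in one component of $\Hy-S$. We call this choice of a component, for every $S$, the {\bf label} of $w$. By (\ref{steep}), its value at a given $S$ is locally constant on the space of $K$-steep rays.

\begin{lem}\label{label}
No label has a finite $\Gamma$-orbit.
\end{lem}

\begin{proof}
Suppose a subgroup of finite index fixes the label $\xi$. Let $S$ be a singular leaf. It has at least three complementary components, so one of its half-leaves $\sigma$ does not border $\xi(S)$. In the finite covering, $\sigma$ gives a noncompact surface, which passes twice through some flow box.

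So two translates $\sigma_1\subset S_1$ and $\sigma_2\subset S_2$ cross a common unstable segment. Then $S_2$ lies in a component of $\Hy-S_1$ which borders $\sigma_1$, hence not in $\xi(S_1)$. Likewise $S_1$ does not lie in $\xi(S_2)$. It follows that $\xi(S_1)$ and $\xi(S_2)$ are disjoint. But both contain the end of one ray.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
The curves as in Lemma \ref{wall} form a family. Let $\Cc$ be a minimal subfamily. For $C\in\Cc$, all points of the connected set $C-\{z\}$ have the same label $\xi(C)$. Let $\zeta(C)$ be the label of $z$. Neither label depends on the choice of $z$, and for each $S$ their values at $S$ are locally constant on $\Cc$.

If no two curves of $\Cc$ cross, we apply Theorem \ref{T3}. Otherwise, by minimality, every curve crosses another one. Then the equivalence relation generated by crossing has open classes. Two crossing curves cannot lie in opposite closed discs bounded by a third curve. So Lemma \ref{split} applies unless there is only one class. By Lemma \ref{label}, this is ruled out by the following claim.

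\medskip
\noindent{\bf Claim:} {\em Either any two crossing curves have the same $\xi$, or any two crossing curves have the same set $\{\xi,\zeta\}$.}
\medskip

Crossing curves $C,C'$ have at least two common points. So either they share a point other than $z,z'$, and then $\xi(C)=\xi(C')$, or else
\begin{equation}\label{swap}
\xi(C)=\zeta(C'),\qquad \zeta(C)=\xi(C').
\end{equation}
Suppose that some crossing pair has $\xi(C)\ne\xi(C')$. Both conditions persist when $C$ is moved slightly, and therefore so does (\ref{swap}). Thus $(\xi,\zeta)$ is constant near $C$. By minimality it is locally constant on $\Cc$.

Now let $C_1,C_2$ be any crossing pair which shares a point $w\ne z_1,z_2$. Move points tending to $w$ along a ray into a compact set by $g_n\in\Gamma$. Along a subsequence, $g_nC_1$ and $g_nC_2$ converge in $\Cc$, and $g_nz_1$ and $g_nz_2$ have the same limit. The two limit curves therefore have the same $\zeta$. By local constancy, $\zeta(g_nC_1)=\zeta(g_nC_2)$ for large $n$. Hence $\zeta(C_1)=\zeta(C_2)$, which proves the claim.
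\end{proof}

\section{Proof of the main theorems}\label{S7}

\begin{proof}[Proof of Theorem \ref{T2}]
If the flow is quasigeodesic, apply Proposition \ref{P1} and Theorem \ref{T3}. If not, it has a singular orbit by (P4), and Proposition \ref{P2} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The manifold is irreducible, with infinite fundamental group. If it is Haken, an incompressible surface is a tight lamination. Otherwise, by geometrization, it is Seifert fibered or hyperbolic. On a Seifert fibered manifold, the flow is a geodesic flow up to finite coverings \cite{bf}, hence an $\R$-covered Anosov flow. The stable foliation of an $\R$-covered Anosov flow has leaf space $\R$, so it is tight. In all remaining cases Theorem \ref{T2} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
By the theorem of Frankel and Landry \cite{fl}, or by (P4), the manifold has a quasigeodesic pseudo-Anosov flow. Proposition \ref{P1} and Theorem \ref{T3} give a quasigeodesic lamination. If all its complementary regions were $I$-bundles, filling them with parallel leaves would give a foliation with uniformly quasi-isometrically embedded leaves. Such foliations do not exist in closed hyperbolic 3-manifolds \cite{fe92}. So the lamination is genuine.
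\end{proof}

\begin{thebibliography}{99}
\bibitem{ah} L.\ Ahlfors, {\em Quasiconformal reflections}, Acta Math.\ {\bf 109} (1963).
\bibitem{alm} F.\ Alcalde Cuesta, \'A.\ Lozano Rojo, M.\ Macho Stadler, {\em Transversely Cantor laminations as inverse limits}, Proc.\ Amer.\ Math.\ Soc.\ {\bf 139} (2011).
\bibitem{bf} T.\ Barbot, S.\ Fenley, {\em Pseudo-Anosov flows in toroidal manifolds}, Geom.\ Topol.\ {\bf 17} (2013).
\bibitem{bon} F.\ Bonahon, {\em Bouts des vari\'et\'es hyperboliques de dimension 3}, Ann.\ of Math.\ {\bf 124} (1986).
\bibitem{bs} F.\ Bonsante, J.-M.\ Schlenker, {\em Maximal surfaces and the universal Teichm\"uller space}, Invent.\ Math.\ {\bf 182} (2010).
\bibitem{bow} B.\ Bowditch, {\em Treelike structures arising from continua and convergence groups}, Mem.\ Amer.\ Math.\ Soc.\ {\bf 139} (1999).
\bibitem{cal1} D.\ Calegari, {\em Leafwise smoothing laminations}, Algebr.\ Geom.\ Topol.\ {\bf 1} (2001).
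\bibitem{cal2} D.\ Calegari, {\em Problems in foliations and laminations of 3-manifolds}, Proc.\ Sympos.\ Pure Math.\ {\bf 71} (2003).
\bibitem{cd} D.\ Calegari, N.\ Dunfield, {\em Laminations and groups of homeomorphisms of the circle}, Invent.\ Math.\ {\bf 152} (2003).
\bibitem{can} A.\ Candel, {\em Uniformization of surface laminations}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ {\bf 26} (1993).
\bibitem{ct} J.\ Cannon, W.\ Thurston, {\em Group invariant Peano curves}, Geom.\ Topol.\ {\bf 11} (2007).
\bibitem{cs} M.\ Culler, P.\ Shalen, {\em Varieties of group representations and splittings of 3-manifolds}, Ann.\ of Math.\ {\bf 117} (1983).
\bibitem{fe92} S.\ Fenley, {\em Quasi-isometric foliations}, Topology {\bf 31} (1992).
\bibitem{fe99} S.\ Fenley, {\em Foliations with good geometry}, J.\ Amer.\ Math.\ Soc.\ {\bf 12} (1999).
\bibitem{fe16} S.\ Fenley, {\em Quasigeodesic pseudo-Anosov flows in hyperbolic 3-manifolds and connections with large scale geometry}, Adv.\ Math.\ {\bf 303} (2016).
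\bibitem{fe22} S.\ Fenley, {\em Non $\R$-covered Anosov flows in hyperbolic 3-manifolds are quasigeodesic}, arXiv:2210.09238.
\bibitem{fm} S.\ Fenley, L.\ Mosher, {\em Quasigeodesic flows in hyperbolic 3-manifolds}, Topology {\bf 40} (2001).
\bibitem{fl} S.\ Frankel, M.\ Landry, {\em From quasigeodesic to pseudo-Anosov flows}, arXiv:2510.02217.
\bibitem{fhs} M.\ Freedman, J.\ Hass, P.\ Scott, {\em Least area incompressible surfaces in 3-manifolds}, Invent.\ Math.\ {\bf 71} (1983).
\bibitem{gmt} D.\ Gabai, R.\ Meyerhoff, N.\ Thurston, {\em Homotopy hyperbolic 3-manifolds are hyperbolic}, Ann.\ of Math.\ {\bf 157} (2003).
\bibitem{go} D.\ Gabai, U.\ Oertel, {\em Essential laminations in 3-manifolds}, Ann.\ of Math.\ {\bf 130} (1989).
\bibitem{ku} T.\ Kuessner, {\em Generalizations of Agol's inequality and nonexistence of tight laminations}, arXiv:math/0506528.
\bibitem{li} T.\ Li, {\em Compression branched surfaces and tight essential laminations}, Preprint, as quoted in \cite{ku}.
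\bibitem{mas} B.\ Maskit, {\em A theorem on planar covering surfaces with applications to 3-manifolds}, Ann.\ of Math.\ {\bf 81} (1965).
\bibitem{ss} P.\ Scott, G.\ Swarup, {\em Regular neighbourhoods and canonical decompositions for groups}, Ast\'erisque {\bf 289} (2003).
\bibitem{se} A.\ Seppi, {\em Maximal surfaces in Anti-de Sitter space, width of convex hulls and quasiconformal extensions of quasisymmetric homeomorphisms}, J.\ Eur.\ Math.\ Soc.\ {\bf 21} (2019).
\end{thebibliography}
\end{document}
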